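\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{\varepsilon}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[The Erd\H{o}s matching conjecture in every uniformity]{The Erd\H{o}s matching conjecture for large matchings in every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $s_0$ such that the Erd\H{o}s Matching Conjecture holds for all $s\ge s_0$, all $k$ and all $n\ge k(s+1)$, and we determine the extremal families. This was previously known when $s$ is sufficiently large in terms of $k$. It follows that the minimum $d$-degree threshold for perfect fractional matchings in $k$-uniform hypergraphs is attained by the space barrier whenever $n/k$ is an integer larger than $s_0$. The proof uses the Ehrhard--Borell inequality to reduce the problem to a tail inequality for sums of Poisson variables, which we prove with stability.
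\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Erd\H{o}s Matching Conjecture}

Write $[n]=\{1,\dots,n\}$. A family $\F\subseteq\binom{[n]}k$ is also called a \emph{$k$-graph}, and its \emph{density} is $|\F|/\binom nk$. A \emph{matching} in $\F$ is a set of pairwise disjoint members, and $\nu(\F)$ is the largest size of a matching. We study the following conjecture from 1965.

\begin{conjecture}\cite{Erd}\label{conj}
If $n\ge k(s+1)$ and $\F\subseteq\binom{[n]}k$ satisfies $\nu(\F)\le s$, then
\begin{equation}\label{eq:emc}
|\F|\le\max\left\{\binom{k(s+1)-1}{k},\ \binom nk-\binom{n-s}k\right\}.
\end{equation}
\end{conjecture}

The two terms are the sizes of the \emph{clique} and the \emph{cover},
\[
\K:=\binom{[k(s+1)-1]}k,\qquad \A:=\left\{F\in\binom{[n]}k:F\cap[s]\ne\emptyset\right\}.
\]
For $k\ge2$ and $n\ge k(s+1)+s$ the cover is the larger one, because
\begin{equation}\label{eq:larger}
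|\A|\ge s\binom{n-s}{k-1}>s\binom{k(s+1)-1}{k-1}=|\K|.
\end{equation}

Conjecture~\ref{conj} is known for $s=1$ \cite{EKR}, for $k=2$ \cite{EG}, for $k=3$ \cite{Fr17,LM} and for $n=k(s+1)$ \cite{Kle}. Frankl \cite{Fr13} proved it for $n\ge(2k-1)s+k$. For smaller $n$, Han \cite{Han} showed that
\begin{equation}\label{eq:han}
|\F|\le|\A|+\frac{(2-\alpha)k-1}{\alpha k-1}\,s\binom{n-s-1}{k-1}
\end{equation}
whenever $1<\alpha\le2-1/k$ and $n\ge\alpha k(s+1)+k-1$. Frankl and Kupavskii \cite{FK} proved the conjecture for $n\ge(5k-2)s/3$ and $s$ larger than an absolute constant. At the other end, Kolupaev and Kupavskii \cite{KK} proved it for $n<(k+1/(100k))(s+1)$ and $s>101k^3$.

The recent proofs of the conjectures of Feige \cite{Fu,NW} and Samuels \cite{Ling} led to rapid progress for fixed $k$. Cao, Liu and Zhang \cite{CLZ} settled the range $n\ge(k+1)s$ for $s$ large in terms of $k$. Chi, Sun and Wang then covered all $n$.

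\begin{theorem}\cite[Theorem 1.4]{CSW}\label{thm:CSW}
For every $k\ge3$ there is $s(k)$ such that Conjecture~\ref{conj} holds for $s\ge s(k)$, with equality only for copies of $\K$ or $\A$.
\end{theorem}

A proof of the full conjecture is claimed in the preprint \cite{Mis}. The later papers \cite{CLZ,CSW} treat the conjecture as open, and we do not use \cite{Mis}. Our main result removes the dependence on $k$ from Theorem~\ref{thm:CSW}.

\begin{theorem}\label{thm:main}
There is an absolute constant $s_0$ such that the following holds for all $k\ge3$, $s\ge s_0$ and $n\ge k(s+1)$. Every $\F\subseteq\binom{[n]}k$ with $\nu(\F)\le s$ satisfies \eqref{eq:emc}, and equality holds only if $\F$ is a copy of $\K$ or $\A$.
\end{theorem}

Let us compare this with the results above. When $k$ is large in terms of $s$, they leave open the whole interval $k(s+1)<n<(5k-2)s/3$. Theorem~\ref{thm:main} closes this interval for every $s\ge s_0$, and in particular replaces \eqref{eq:han} by the exact maximum. It falls short of the full conjecture, since the finitely many values $2\le s<s_0$ remain. Our proof uses compactness, and we do not compute $s_0$. Theorem~\ref{thm:CSW} is used only for $k$ below an absolute constant.

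\subsection{Perfect matchings via minimum degree conditions}

For a $k$-graph $H$, let $\delta_d(H)$ be the least number of edges containing a set of $d$ vertices. A \emph{fractional matching} gives nonnegative weights to the edges so that every vertex lies in edges of total weight at most $1$. Its \emph{size} is the sum of all weights. Let $f_d(k,n)$ be the least integer $M$ such that every $n$-vertex $k$-graph with $\delta_d\ge M$ has a fractional matching of size $n/k$.

Han \cite{Han} used \eqref{eq:han} to bound $f_d(k,n)$, and hence the corresponding threshold for perfect matchings. For fixed $k$ and large $n$ the latter threshold has since been determined \cite{CLZ,HLWY}. Theorem~\ref{thm:main} gives the exact fractional threshold already when $n$ is linear in $k$.

\begin{corollary}\label{cor}
If $1\le d\le k-2$, $k\mid n$ and $n/k>s_0$, then
\[
f_d(k,n)=\binom{n-d}{k-d}-\binom{n-d-n/k+1}{k-d}+1.
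\]
\end{corollary}

\begin{proof}
Let $M$ be the right-hand side and let $s=n/k-1$. The cover $\A$ has $\delta_d=M-1$ and no fractional matching of size $n/k$. Conversely, $n-d\ge(k-d)(s+1)+s$. So by \eqref{eq:larger} and Theorem~\ref{thm:main} (or \cite{EG} if $k-d=2$), every $(k-d)$-graph with $n-d$ vertices and at least $M$ edges has a matching of size $n/k$. By \cite[Proposition 4.1]{KOT}, a number of edges that forces a fractional matching of size $n/k$ in such $(k-d)$-graphs is an upper bound on $f_d(k,n)$.
\end{proof}

\subsection{Stability and a tail inequality}

From now on we write
\[
t:=s+1,\qquad c^*:=1-\log(e-1)=0.4586\ldots,
\]
so that $e^{-c^*}=1-1/e$. Asymptotic statements refer to sequences, whose index we suppress. When $k,t\to\infty$, no relation between the two rates is assumed. If moreover $n=(k+c+o(1))t$ with $c\ge0$ fixed, then the densities of $\K$ and $\A$ tend to $e^{-c}$ and $1-1/e$. So the two constructions cross at $c=c^*$.

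A family is \emph{stable} if it is closed under replacing an element of a member by a smaller element outside that member. The main step towards Theorem~\ref{thm:main} is the following.

\begin{theorem}\label{thm:stab}
Let $k,t\to\infty$ and $n=(k+c^*+o(1))t$. Let $\F\subseteq\binom{[n]}k$ be stable with $\nu(\F)<t$ and density at least $1-1/e-o(1)$. Then along a subsequence, $\F\setminus\K$ or $\F\setminus\A$ has density $o(1)$.
\end{theorem}

For fixed $k$, statements of this kind are proved by passing to fractional matchings and using duality \cite{AFHRRS,CLZ,CSW}. We cannot do this directly, as $k$ may be much larger than $t$. Instead we use duality only on the first and last $O(t)$ vertices, where a random $k$-set looks like a Poisson process. On the remaining vertices it looks like a Brownian bridge, and the Ehrhard--Borell inequality supplies $t$ members whose fluctuations cancel. These vertices then contribute a single Gaussian variable to the dual problem.

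A \emph{Poisson sum} is a random variable
\[
D=a+\lambda W+\sum_y yN_y,
\]
where $a\in\mathbb R$, $\lambda\ge0$, and $y$ ranges over a finite set of nonzero reals, the \emph{jumps}. Here $W$ is standard normal, $N_y$ is Poisson with mean $\pi_y>0$, and these variables are independent. We call $\pi_y$ the \emph{intensity} of $y$, and say that $y$ \emph{occurs} if $N_y\ge1$.

\begin{theorem}\label{thm:tail}
Consider a sequence of nonconstant variables $D=D'+\Lambda N$. Here $\Lambda\ge0$, $D'$ is a Poisson sum with mean zero and all jumps at most $\Lambda$, and $N$ is an independent Poisson variable with mean $c\to c^*$. If $\P(D>0)\le1/e+o(1)$, then along a subsequence one of the following holds.
\begin{enumerate}
\item[(a)] $\P(D\le0,\ N\ge1)\to0$.
\item[(b)] For suitable $h>0$, the jumps smaller than $-h$ have total intensity $1+o(1)$, and the probability that $D\le0$ while none of them occurs tends to $0$.
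\end{enumerate}
\end{theorem}

This is a limiting form of the inequality for i.i.d.\ sums in \cite[Theorem 1.2]{CSW}. The equality cases for each fixed $k$ do not give the stability that we need, so we prove it directly.

\section{Proof of Theorem~\ref{thm:tail}}

We build on Ling's proof of Samuels' conjecture \cite{Ling}, in the simplified form of \cite{HN,MS}. The quantities $r$ and $b$ below, and the use of the conditional variance to find a move that does not decrease $r$, come from there. The additional ingredient is a lower bound on this variance for Poisson sums.

For a Poisson sum $D$ with $\P(D>0)>0$, put
\[
q:=\P(D>0),\quad r:=\E[D\mid D>0],\quad b:=r-\E D\ge0,\quad v:=\Var(D\mid D>0).
\]
Suppose first that $\lambda=0$. For a jump $y$, let
\[
\rho_y:=\frac{\P(D+y>0)}q,\qquad \gamma_y:=\frac{\E[(D+y-r)\one_{D+y>0}]}q.
\]
The identity $\E[N_yf(N_y)]=\pi_y\E f(N_y+1)$ gives
\[
\E[(D-\E D)f(D)]=\sum_y\pi_yy\,\E[f(D+y)-f(D)].
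\]
Taking $f(x)=\one_{x>0}$ and $f(x)=(x-r)\one_{x>0}$, we get
\begin{equation}\label{eq:stein}
b=\sum_y\pi_yy(\rho_y-1),\qquad v=\sum_y\pi_yy\gamma_y.
\end{equation}
Every term of the first sum is nonnegative. Since $y\one_{x>0}\le(x+y)^+-x^+\le y\one_{x+y>0}$, we also have
\begin{equation}\label{eq:convex}
y\le\gamma_y+r(\rho_y-1)\le y\rho_y.
\end{equation}
Hence $v+rb\le\sum_{y<0}\pi_yy^2+\sum_{y>0}\pi_yy^2\rho_y$. If all jumps are at most $1$, it follows that
\begin{equation}\label{eq:var}
v+(r-1)b\le\Var D.
\end{equation}
If $\lambda>0$, replace $W$ by $(R-N_R)/\sqrt R$, where $N_R$ is Poisson with mean $R$. This introduces only a negative jump, and $q,r,b,v$ converge to their original values as $R\to\infty$. So \eqref{eq:var} also holds for $\lambda>0$.

Let $\theta:=9/20$, and note that $\theta<c^*$.

\begin{lemma}\label{lem:J}
If all jumps of the Poisson sum $D$ are at most $1$ and $r>2$, then
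\[
J(D):=\log q+\frac b{r-\theta}\ge0.
\]
\end{lemma}

\begin{proof}
By the approximation above we may assume $\lambda=0$. Suppose $J(D)=-\eta<0$. Consider the Poisson sums obtained from $D$ by lowering the intensities of negative jumps, possibly to zero, and by adding positive jumps of $D$ to the constant term, with repetitions allowed. Keep those with $r\ge2$ and $J\le-\eta$. They satisfy $q\le e^{-\eta}$, so only finitely many constant terms appear. As $q$ and $r$ are continuous in the intensities, one of these sums has the largest mean. From now on $D$ denotes this one. Since $q<1$, we have $b>0$.

Let $y<0$ be a jump. If we lower $\pi_y$ at unit speed, the mean increases, and $\log q$, $r$, $b$ have derivatives $1-\rho_y$, $-\gamma_y$, $y-\gamma_y$. By \eqref{eq:convex}, $0\le r(1-\rho_y)\le\gamma_y-y$. So the derivative of $J$ is
\[
1-\rho_y-\frac{\gamma_y-y}{r-\theta}+\frac{b\gamma_y}{(r-\theta)^2}\le\frac{b\gamma_y}{(r-\theta)^2}.
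\]
If $\gamma_y<0$, then $r$ increases and $J$ decreases, contrary to the choice of $D$. Thus $\gamma_y\ge0$ for all negative jumps. Let $\mathcal U$ be the set of jumps $y>0$ with $\gamma_y>0$. By \eqref{eq:stein},
\begin{equation}\label{eq:vU}
v\le\sum_{y\in\mathcal U}\pi_yy\gamma_y.
\end{equation}

Suppose $\mathcal U=\emptyset$. Then $v=0$, so $r$ is the only positive value of $D$. Hence there is no positive jump, the constant term is $r$, and all jumps are at most $-r$. Then $\log q=-\sum\pi_y$ and $b\ge r\sum\pi_y$, so $J\ge0$, a contradiction.

Now let $y\in\mathcal U$, and put $g:=\gamma_y/\rho_y>0$ and $\Delta:=y-g$. The values of $q,r,b$ for $D+y$ are $q\rho_y$, $r+g$ and $b-\Delta$. In particular $b\ge\Delta$. From \eqref{eq:convex} we get $\Delta\ge0$ and
\begin{equation}\label{eq:rho}
\frac{r+y}{r+g}\le\rho_y\le\frac r{r-\Delta}\le2.
\end{equation}
For $0\le x\le1/2$ we have $-\log(1-x)\le x/(1-9x/16)$. Indeed, the right side minus the left side vanishes at $0$, first increases and then decreases, and is positive at $1/2$. So $\log\rho_y\le\Delta/(r-9\Delta/16)$. The choice of $D$ gives $J(D+y)>J(D)$, and therefore
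\[
0<\frac{\Delta}{r-9\Delta/16}-\frac\Delta{r-\theta}-\frac{(b-\Delta)g}{(r-\theta)(r+g-\theta)}.
\]
Equivalently,
\[
(b-\Delta)g<\frac9{16}\,\Delta(\Delta-0.8)\,\frac{r+g-\theta}{r-9\Delta/16}.
\]
This forces $\Delta>0.8$, so $y>0.8$ and $g\le1-\Delta<0.2$. As $r\ge2$, the last fraction is at most $28/23$. Thus
\[
\frac{bg}\Delta<1-\Delta+0.7(\Delta-0.8)<0.2.
\]
By \eqref{eq:rho}, $\rho_y\le(\rho_y-1)(r+1)/\Delta$. Hence $\gamma_y=\rho_yg$ satisfies both $\gamma_y\le(\rho_y-1)(r+1)/(5b)$ and $\gamma_y\le0.4\le y/2$. Inserting these into \eqref{eq:vU} and using \eqref{eq:stein}, we obtain
\begin{equation}\label{eq:vsmall}
v\le\frac{r+1}5\qquad\text{and}\qquad v<\sigma^2:=\sum_{y\in\mathcal U}\pi_yy^2.
\end{equation}

To contradict \eqref{eq:vsmall}, write $D=X+U(1)$, where $U(u)$ is the compound Poisson process with jumps $y\in\mathcal U$ at rates $\pi_y$, and $X$ is independent of $U$. Let $T$ be the first time $u\ge0$ with $X+U(u)>0$. Then $D>0$ if and only if $T\le1$. On this event, condition on $X$ and on the process up to time $T$. The conditional mean and variance of $D$ are
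\[
M=X+U(T)+(1-T)\sum_{y\in\mathcal U}\pi_yy,\qquad V=(1-T)\sigma^2.
\]
If $T=0$, then $V=\sigma^2>v$. If $T>0$, then $X+U(T)\le1$. Since all $y\in\mathcal U$ exceed $0.8$, this gives $V\ge0.8(M-1)$, and so
\[
(M-r)^2+V\ge0.8(r-1)-0.16>\frac{r+1}5\ge v.
\]
In both cases $(M-r)^2+V>v$. But the mean of $(M-r)^2+V$ given $T\le1$ is exactly $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
We pass to subsequences freely. Suppose first that $\Lambda>0$, and scale so that $\Lambda=1$. If $D'=0$ then (a) holds. Otherwise let $q',r'$ be the values of $q,r$ for $D'$, so that $\E(D')^-=\E(D')^+=q'r'$. As in \cite{CSW}, we first compare the two tails of $D'$. We have
\[
\P(D\le0)=e^{-c}(1-q'+S),\qquad S:=\sum_{j\ge1}\frac{c^j}{j!}\,\P(D'\le-j)\le c\,\E(D')^-=cq'r'.
\]
If $r'\le2.1$, then $S\le0.97q'$. Since $\P(D\le0)\ge e^{-c}-o(1)$, we get $q'\to0$ and $S\to0$, which is (a).

If $r'>2.1$, then Lemma~\ref{lem:J} gives $q'\ge e^{-2.1/1.65}$, so $q'r'>0.58$. As $\E(D'+j)^+\ge j$, we get
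\[
qr=\E D^+\ge e^{-c}q'r'+c>0.8.
\]
Thus $r>2$. Lemma~\ref{lem:J} now gives $\log q\ge-1+(c-\theta)/(r-\theta)$, which forces $r\to\infty$. If instead $\Lambda=0$, there is no positive jump and we may scale $D$ so that $r\to\infty$.

So we may assume that all jumps are at most $1$, that $0\le\E D\le1$ and that $r\to\infty$. By Lemma~\ref{lem:J}, $q\to1/e$ and $J(D)\to0$. For $\tau\ge0$, let the law of $D_\tau$ have density $e^{\tau x}/\E e^{\tau D}$ with respect to the law of $D$. This is a Poisson sum with the same jumps. The derivatives of $\log q_\tau$, $r_\tau$ and $\E D_\tau$ are $b_\tau$, $v_\tau$ and $\Var D_\tau$. By \eqref{eq:var}, the derivative of $b_\tau$ is at most $-(r_\tau-1)b_\tau$, so
\[
\frac d{d\tau}J(D_\tau)\le\frac{b_\tau}{r_\tau-\theta}-\frac{b_\tau v_\tau}{(r_\tau-\theta)^2}.
\]
Since $q_\tau\to1$ as $\tau\to\infty$, there is $\tau_1$ with $q_{\tau_1}=1/2$. On $[0,\tau_1]$ we have $0\le\E D_\tau\le r_\tau/2$, so $r_\tau/2\le b_\tau\le r_\tau$. Integrating and using Lemma~\ref{lem:J}, we get
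\[
0\le J(D_{\tau_1})\le J(D)+\frac{\log(1/(2q))}{r-\theta}-\frac12\log\frac{r_{\tau_1}}r.
\]
Hence $r_{\tau_1}/r\to1$. Also $\log(1/(2q))=\int_0^{\tau_1}b_\tau\,d\tau\le\tau_1r_{\tau_1}$, so eventually $\tau_1\ge0.3/r$.

Let $Y$ be distributed as $D/r-1$ given $D>0$, and put $I:=\E[Y(e^{0.3Y}-1)]$. We have $\E Y=0$, and $\E e^{0.3Y}\le1+0.3I$ because $e^x\le1+xe^x$. Therefore
\[
0\le\frac I{1+0.3I}\le\frac{r_{0.3/r}}r-1\to0.
\]
So $I\to0$, and $Y\to0$ in probability.

Since $\E|D/r|\le2$, we may assume that $D/r$ converges in law. The limit is infinitely divisible. It equals $1$ with probability $1/e$ and is at most $0$ otherwise. So it has the form $1-V$, where $V$ is compound Poisson and its L\'evy measure has total mass $1$ and is supported on $[1,\infty)$.

Convergence of infinitely divisible laws implies weak convergence of the L\'evy measures away from $0$ \cite[Theorem 8.7]{Sato}. Hence the jumps of $D$ smaller than $-r/2$ have total intensity $1+o(1)$, and their contribution to $D/r$ converges in law to $-V$. Dividing characteristic functions, we see that the rest of $D/r$ converges to $1$. This proves (b) with $h=r/2$.
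\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}

We need two results from probability. Let $\Phi$ be the standard normal distribution function, and write $\bar u:=\min\{u,1-u\}$. The first result is a special case of Borell's extension of Ehrhard's inequality; see also \cite{BH}.

\begin{theorem}\cite{Bor}\label{thm:borell}
Let $\mu$ be a nondegenerate centred Gaussian measure on $\mathbb R^d$, and let $A_1,\dots,A_t$ be closed sets of positive measure. If $\sigma_1,\dots,\sigma_t\in(0,1]$ and $\sum\sigma_i\ge1$, then
\[
\Phi^{-1}\bigl(\mu(\sigma_1A_1+\dots+\sigma_tA_t)\bigr)\ge\sum_i\sigma_i\Phi^{-1}(\mu(A_i)).
\]
\end{theorem}

\begin{theorem}\cite[Theorem 1]{MvZ}\label{thm:MvZ}
There are absolute constants $C,\lambda>0$ with the following property. For every $k$, one can couple $k$ independent uniform points of $[0,1]$ with a Brownian bridge $B$ so that, if $A(u)$ is the number of points in $[0,u]$, then for all $1\le d\le k$ and $z\ge0$,
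\[
\P\Bigl(\sup_{\bar u\le d/k}|A(u)-ku-\sqrt k\,B(u)|>C\log d+z\Bigr)\le Ce^{-\lambda z}.
\]
\end{theorem}

We first transfer Theorem~\ref{thm:MvZ} to random subsets. Put $\omega_k(u):=(1+k\bar u)^{1/3}$.

\begin{lemma}\label{lem:couple}
There is an absolute constant $C_0\ge1$ such that for $1\le k\le m/2$, a uniformly random $F\in\binom{[m]}k$ can be coupled with a Brownian bridge $B$ so that
\[
\Bigl||F\cap[x]|-\frac{kx}m-\sqrt{k(1-k/m)}\,B(x/m)\Bigr|\le\xi\,\omega_k(x/m)\quad\text{for all }x\in[m],
\]
where $\E\xi^2\le C_0^2$.
\end{lemma}

\begin{proof}
In this proof $\xi$ denotes a nonnegative random variable, varying from line to line, each of whose moments is bounded independently of $k$ and $m$. Sums and products of such variables are of the same kind.

Let $p=k/m$. Take independent copies $(A_1,B_1)$ and $(A_2,B_2)$ of the coupling in Theorem~\ref{thm:MvZ}, with $k$ and $m-k$ points. Let $u_1<\dots<u_m$ be all the points, and let $F$ be the set of ranks of the first sample. Then $F$ is uniform, and $B:=\sqrt{1-p}\,B_1-\sqrt p\,B_2$ is a Brownian bridge. At $u=u_x$ we have
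\[
|F\cap[x]|-px=(1-p)(A_1(u)-ku)-p(A_2(u)-(m-k)u).
\]
Apply Theorem~\ref{thm:MvZ} with a union bound over dyadic $d$. Since $p\log(2+m\bar u)\le1+\log(2+k\bar u)$, we get
\begin{equation}\label{eq:c1}
\bigl||F\cap[x]|-px-\sqrt{k(1-p)}\,B(u_x)\bigr|\le\xi\log(2+k\bar u_x)\quad\text{for all }x.
\end{equation}

It remains to replace $u_x$ by $x/m$. We may assume $x<m$. Let $x':=\min\{x,m-x\}$. The beta variable $u_x$ satisfies $\E|mu_x-x|^a\le C_a(x')^{a/2}$ for every $a \geq 1$. Summing over $x$ for $a>10$ shows that $|mu_x-x|\le\xi(x')^{0.6}$ for all $x<m$. Hence
\begin{equation}\label{eq:c2}
k|u_x-x/m|\le\xi(px')^{0.6}.
\end{equation}
For integers $0\le i\le k$ and $h\ge1$, the oscillation of $\sqrt k\,B$ on $[(i-h)/k,(i+h)/k]\cap[0,1]$ has $a$-th moment at most $C_ah^{a/2}$. Divide it by $h^{0.51}(1+\min\{i,k-i\})^{0.01}$, and sum the $a$-th moments over $i$ and $h$ for $a>100$. This gives
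\begin{equation}\label{eq:c3}
\sqrt k\,|B(u)-B(u')|\le\xi(1+k|u-u'|)^{0.51}(1+k\bar u)^{0.01}\quad\text{for all }u,u'.
\end{equation}
Take $u=x/m$ and $u'=u_x$, so that $k\bar u=px'$. The lemma follows from \eqref{eq:c1}--\eqref{eq:c3}, because $0.6\cdot0.51+0.01<1/3$.
\end{proof}

The next lemma is the rounding step. Its error term does not depend on $k$.

\begin{lemma}\label{lem:balance}
For every $\e\in(0,1)$ there is an integer $\Gamma=\Gamma(\e)\ge1$ such that the following holds. Let $1\le k\le m/2$. For $i\in[t]$, let $0\le k_i\le k$, let $\G_i\subseteq\binom{[m]}{k_i}$ have density $a_i>0$, and put $\sigma_i:=\sqrt{k_i(1-k_i/m)/k}$. Suppose that
\[
\sum_i\sigma_i\ge3,\qquad\sum_ia_i^{-1/2}\le t/\e,\qquad\sum_i\sigma_i\Phi^{-1}((1-\e)a_i)\ge\e t.
\]
Then there are $G_i\in\G_i$ such that $\sum_i\bigl(|G_i\cap[x]|-k_ix/m\bigr)\le\Gamma t$ for all $x\in[m]$.
\end{lemma}

\begin{proof}
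Indices with $k_i=0$ can be ignored. Let $\mu$ be the law of $(B(x/m))_{0<x<m}$ on $\mathbb R^{m-1}$. Put $\xi_i:=C_0(\e a_i)^{-1/2}$ and $K:=C_0\e^{-3/2}$, so that $\sum\xi_i\le Kt$. Let $A_i$ be the closed set of those $g\in\mathbb R^{m-1}$ for which some $G\in\G_i$ satisfies
\[
\bigl||G\cap[x]|-k_ix/m-\sqrt k\,\sigma_ig(x)\bigr|\le\xi_i\,\omega_k(x/m)\quad\text{for all }0<x<m.
\]
Lemma~\ref{lem:couple} and Markov's inequality give $\mu(A_i)\ge(1-\e)a_i$.

As $\sigma_i\le1$, we can split the indices into two classes, each with $\sum\sigma_i\ge1$. Let $S_1,S_2$ be the sums of the sets $\sigma_iA_i$ over the two classes. By Theorem~\ref{thm:borell},
\[
\Phi^{-1}(\mu(S_1))+\Phi^{-1}(\mu(S_2))\ge\e t.
\]
Let $L:=K^2/\e^2$ and $f:=Kk^{-1/2}(\omega_k-L)^+$. Then $f(0)=f(1)=0$ and
\[
\int_0^1f'(u)^2\,du\le\frac{2K^2}9\int_{L^3}^\infty z^{-4/3}\,dz=\frac{2K^2}{3L}<\e^2.
\]
So the vector $h:=(f(x/m))_{0<x<m}$ has Cameron--Martin norm less than $\e$. By the Neyman--Pearson lemma, translating a set by a vector of norm $\rho$ lowers $\Phi^{-1}\circ\mu$ by at most $\rho$. Since $\mu$ is symmetric, it follows that $\mu(S_1)+\mu(-th-S_2)>1$.

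Hence these two sets meet, that is, there are $g_i\in A_i$ with $\sum\sigma_ig_i=-th$. The corresponding sets $G_i$ satisfy, with $\omega=\omega_k(x/m)$,
\[
\sum_i\bigl(|G_i\cap[x]|-k_ix/m\bigr)\le-tK(\omega-L)^++tK\omega\le KLt.
\]
So we can take $\Gamma=\lceil KL\rceil$.
\end{proof}

Families $\G_1,\dots,\G_t$ are \emph{cross-dependent} if there are no pairwise disjoint sets $G_i\in\G_i$. We use the following standard observation.

\begin{lemma}\label{lem:hall}
Let $\G_1,\dots,\G_t$ be stable families on $[m]$. If there are $G_i\in\G_i$ with $\sum_i|G_i\cap[x]|\le x$ for all $x\in[m]$, then the families are not cross-dependent.
\end{lemma}

\begin{proof}
List the elements of all the $G_i$, with multiplicity, in nondecreasing order. The $j$-th entry is at least $j$; replace it by $j$. The new sets are disjoint and, by stability, lie in their families.
\end{proof}

Below, intervals of vertices are intervals of integers.

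\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Suppose the theorem fails. Then for some $\delta>0$, both $\F\setminus\K$ and $\F\setminus\A$ eventually have density at least $\delta$. Fix a small $\e>0$, and let $\Gamma=\Gamma(\e)$ and $c:=c^*-\e$. Let $L$ be a large integer, and put $\kappa:=\Gamma/(L\e)$ and $x_i:=\lfloor i\e t\rfloor$. We partition $[n]$ into
\[
I_i:=(x_{i-1},x_i],\quad J_i:=(kt-x_i,kt-x_{i-1}]\quad(1\le i\le L),\qquad J_0:=(kt,n],\qquad M:=(x_L,kt-x_L].
\]
The \emph{type} $\tau$ of a $k$-set $F$ is the list of the numbers $y_i:=|F\cap I_i|$ and $z_i:=|F\cap J_i|$. Write $Y_i:=y_1+\dots+y_i$ and $Z_i:=z_0+\dots+z_i$.

For uniformly random $F$, the entries of $\tau$ converge in law to independent Poisson variables, with mean $c^*$ for $z_0$ and mean $\e$ for the others. We tilt this law slightly. Let $\P^*$ be the product Poisson law in which $y_1=0$, the other $y_i$ have mean $(1-\kappa)\e$, $z_0$ has mean $c^*$, and the other $z_i$ have mean $(1+\kappa)\e$. By Pinsker's inequality, the total variation distance between the two laws is at most $\e+O(\Gamma/\sqrt{L\e})$. Choose $L$ so that this is at most $2\e$ and $\kappa\le\e$. Under $\P^*$, the means of $Y_i$ and $Z_i$ are
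\[
Y_i^*=(1-\kappa)(i-1)\e,\qquad Z_i^*=c^*+(1+\kappa)i\e.
\]

Fix a finite set $\mathcal T$ of types with $y_1=0$ and $\P^*(\mathcal T)\ge1-\e$. For $\tau\in\mathcal T$, consider the sets $T\subseteq[n]\setminus M$ of type $\tau$, and choose one that maximizes the density of
\[
\G_\tau:=\{F\cap M:F\in\F,\ F\setminus M=T\}\subseteq\binom M{k-|T|}.
\]
Passing to a subsequence, we may assume that this density converges to some $a(\tau)$. To each $\tau\in\mathcal T$ with $a(\tau)>\e$ we assign the vector $V(\tau)$ with coordinates
\[
Y_i^*-Y_i\quad(2\le i\le L),\qquad Z_i-Z_i^*+c\quad(0\le i\le L),\qquad\Phi^{-1}((1-\e)a(\tau))-\e.
\]

We claim that no convex combination of these vectors has all coordinates positive. Otherwise, choose $t$ types whose frequencies tend to the weights of such a combination. Lemma~\ref{lem:balance} applies on $M$ to the corresponding families $\G_\tau$, since all $\sigma_i$ tend to $1$. Adding back the sets $T$, we obtain $F_1,\dots,F_t\in\F$. Let $Q(x):=\sum_j|F_j\cap[x]|$, and let $\Sigma$ denote summation over these $t$ sets. For large $t$, positivity of the coordinates gives
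\[
\Sigma Y_i\le x_{i-1},\quad\Sigma Z_{i-1}\ge x_i\quad(1\le i\le L),\qquad\Sigma Y_L\le x_L-\Gamma t,\qquad\Sigma Z_L\ge x_L+\Gamma t.
\]
If $x\in I_i$, then $Q(x)\le\Sigma Y_i\le x$. If $kt-x_i\le x<kt-x_{i-1}$, then $Q(x)\le kt-\Sigma Z_{i-1}\le x$. If $x\ge kt$, then $Q(x)\le x$ trivially. Finally, if $x=x_L+u|M|\in M$, then
\[
Q(x)\le(1-u)\Sigma Y_L+u(kt-\Sigma Z_L)+\Gamma t\le(1-u)x_L+u(kt-x_L)=x.
\]
By Lemma~\ref{lem:hall}, $\nu(\F)\ge t$. This contradiction proves the claim.

By the separation theorem, there is a nonzero vector with nonnegative coordinates $\lambda_i$, $\lambda_i'$, $\lambda$ whose inner product with every $V(\tau)$ is at most $0$. Let $\tau$ have law $\P^*$, let $W$ be an independent standard normal variable, and put
\[
D:=\sum_{i=2}^L\lambda_i(Y_i^*-Y_i)+\sum_{i=0}^L\lambda_i'(Z_i-Z_i^*+c)+\lambda W.
\]
Given $\tau\in\mathcal T$ with $a(\tau)>\e$, we have $D\le0$ whenever $W\le\Phi^{-1}((1-\e)a(\tau))-\e$. Hence $a(\tau)\le\P^*(D\le0\mid\tau)+2\e$ for all $\tau\in\mathcal T$. So for every set $\mathcal E$ of types,
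\begin{equation}\label{eq:transfer}
\limsup\frac{|\{F\in\F:\text{the type of $F$ is in }\mathcal E\}|}{\binom nk}\le\P^*(D\le0,\ \tau\in\mathcal E)+5\e.
\end{equation}
Taking all types, we get $\P^*(D>0)\le1/e+5\e$.

The variable $D$ is a nonconstant Poisson sum. With $\Lambda:=\sum\lambda_i'$, its mean is $\Lambda c$, its jumps are at most $\Lambda$, and the coefficient of $z_0$ is $\Lambda$. Split $z_0$ into independent Poisson variables with means $\e$ and $c$, and call the second one $N$. Then $D=D'+\Lambda N$ as in Theorem~\ref{thm:tail}, which we now apply to the variables $D$ obtained as $\e\to0$.

In case (a), $\P^*(D\le0,\ z_0\ge1)\to0$. Every member of $\F\setminus\K$ has $z_0\ge1$ or contains the vertex $kt$, and the sets containing $kt$ have density $k/n\to0$. So for small $\e$, \eqref{eq:transfer} contradicts the choice of $\delta$.

In case (b), note that the coefficient of $y_i$ in $D$ is nonpositive and nondecreasing in $i$. So the jumps smaller than $-h$ come from $y_2,\dots,y_j$ for some $j$ with $j\e\to1$, and $\P^*(D\le0,\ Y_j=0)\to0$. Every member of $\F\setminus\A$ has $Y_j=0$ or meets $[x_j]\setminus[s]$. The sets of the second kind have density at most $|j\e-1|+o(1)$. Again \eqref{eq:transfer} contradicts the choice of $\delta$.
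\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first show that a stable family close to $\K$ or $\A$ cannot beat it. Both cases reduce to a statement about nested families of links, in the spirit of \cite{Fr13,Han}. Call a set $G$ \emph{$j$-sparse} if $j|G\cap[x]|\le x$ for all $x\in[t]$.

\begin{lemma}\label{lem:complete}
There is an absolute constant $\eta>0$ with the following property. Let $\ell,t\to\infty$, $0.4t\le m-\ell t\le t$ and $0\le j=o(t)$. Let $\G_1,\dots,\G_t\subseteq\binom{[m]}\ell$ be stable. Suppose that each of the first $j$ families has at least $(j/t)^2\binom m\ell$ members that are $j$-sparse, that the other families have density at least $1/4$, and that all but $o(t)$ of them have density at least $1-\eta$. Then eventually the families are not cross-dependent.
\end{lemma}

\begin{proof}
Let $\Gamma=\Gamma(1/10)$, and partition $[m]$ into $P:=[(\Gamma+1)t]$, $R:=(\ell t,m]$ and the interval $M$ between them. A uniformly random $\ell$-set $G$ contains each vertex with probability at most $1/t$. The sizes $|G\cap P|$ and $|G\cap R|$ are asymptotically independent Poisson variables, with means $\Gamma+1$ and a number in $[0.4,1]$. Choose $\eta$ so that eventually
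\[
\P(G\cap P=\emptyset,\ |G\cap R|=\Gamma+1)\ge100\eta.
\]

For $T_i\subseteq P\cup R$, let $a_i$ be the density of $\{G\cap M:G\in\G_i,\ G\setminus M=T_i\}$ in $\binom M{\ell-|T_i|}$. By averaging, we can choose the sets $T_i$ as follows.
\begin{itemize}
\item If $i\le j$, then $T_i$ is $j$-sparse, $|T_i\cap P|\le\sqrt{t/j}$ and $a_i\ge(j/t)^2/2$. Here we use $\P(|G\cap P|\ge z)\le(\Gamma+1)^z/z!$ and $t/j\to\infty$.
\item If $i>j$ and $\G_i$ has density at least $1-\eta$, then $T_i\subseteq R$, $|T_i|=\Gamma+1$ and $a_i\ge0.99$.
\item For the remaining $o(t)$ indices, $T_i$ has no element $x\le t/8$, $|T_i\cap P|=O(1)$ and $a_i\ge1/10$. Here we use that $G$ has an element $x\le t/8$ with probability at most $1/8$.
\end{itemize}
We have $\sum a_i^{-1/2}\le10t$. The indices of the first and third kinds contribute $o(t)$ in absolute value to $\sum\sigma_i\Phi^{-1}(\min\{0.9a_i,1/2\})$, as $j\sqrt{\log(t/j)}=o(t)$. Those of the second kind have $\sigma_i\to1$ and $\Phi^{-1}(0.9a_i)>1$. So Lemma~\ref{lem:balance} applies on $M$ with $\e=1/10$ and $k=\ell$.

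Adding back the $T_i$, we obtain sets $G_i\in\G_i$. Let $Q(x):=\sum_i|G_i\cap[x]|$. For $x\le t/8$ only the first $j$ sets contribute, so $Q(x)\le x$. For the other $x\in P$ we have $Q(x)\le\sqrt{jt}+o(t)=o(t)$. Moreover,
\[
\sum_i|G_i\cap M|\le\ell t-(\Gamma+1)(t-o(t))=|M|+o(t).
\]
So for $x=|P|+u|M|\in M$ we get $Q(x)\le u|M|+\Gamma t+o(t)\le x$. For $x\in R$, trivially $Q(x)\le\ell t\le x$. Now apply Lemma~\ref{lem:hall}.
\end{proof}

\begin{lemma}\label{lem:nested}
Let $\ell,t\to\infty$ and $0.4t\le m-\ell t\le0.5t$. Let $\G_0\subseteq\G_1\subseteq\dots\subseteq\G_s\subseteq\binom{[m]}\ell$ be stable and cross-dependent. Let $\alpha$ be the density of $\G_0$ and $1-\beta_i$ the density of $\G_i$, and suppose $\sum_{i=1}^s\beta_i=o(t)$. Let $j-1$ be the number of $i\ge1$ with $\beta_i>3/4$. Then:
\begin{enumerate}
\item[(i)] if $\beta_1\le\eta/2$, then $\alpha=O(\beta_1/t^2)$;
\item[(ii)] $t\alpha\le j-1+o(j)$;
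\item[(iii)] at most $o(j)\binom m\ell$ sets $F\in\binom{[m]}{\ell+1}$ satisfy $F\setminus\{\min F\}\in\G_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For an $\ell$-set $G$, let $f(G)$ be the proportion of $\ell$-subsets of $[m]\setminus G$ that are not in $\G_1$. The nontrivial eigenvalues of the normalized adjacency matrix of the Kneser graph have modulus at most $\ell/(m-\ell)$ \cite{Lov}. So $f$ has mean $\beta_1$ and variance $O(\beta_1/t^2)$. If $G\in\G_0$, then the restriction of $\G_1$ to $[m]\setminus G$ is stable and has no matching of size $s$. Lemma~\ref{lem:complete}, with $s$ families and none of the first kind, gives $f(G)>\eta$. Now apply Chebyshev's inequality.

(ii) Note that $j=o(t)$ and that only $o(t)$ of the $\beta_i$ exceed $\eta$. Let $\mathcal S$ consist of the $j$-sparse members of $\G_0$. By Lemma~\ref{lem:complete}, $\mathcal S$ has density less than $(j/t)^2$. A set $G$ that is not $j$-sparse has $|G\cap[ji-1]|\ge i$ for some $i\ge1$. Hence
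\[
\alpha\le\frac{j^2}{t^2}+\sum_{i\ge1}\binom{ji-1}it^{-i}=\frac{j-1}t+O\Bigl(\frac{j^2}{t^2}\Bigr).
\]

(iii) If $F\setminus\{\min F\}$ is not $j$-sparse, then $|F\cap[ji-1]|\ge i+1$ for some $i\ge1$. Since $(\ell+1)/m\le2/t$, such sets $F$ have density at most
\[
\sum_{i\ge1}\binom{ji}{i+1}(2/t)^{i+1}=O(j^2/t^2).
\]
As $\binom m{\ell+1}\le t\binom m\ell$, their number is $o(j)\binom m\ell$. The number of the other sets in question is at most $\sum_{G\in\mathcal S}\min G$. For uniformly random $G$ we have $\P(\min G>x)\le e^{-x\ell/m}$, so $\E(\min G)^4=O(t^4)$. By H\"older's inequality the sum is $O(t(j/t)^{3/2})\binom m\ell=o(j)\binom m\ell$.
\end{proof}

For given $k$ and $s$, the size of $\A$ increases with $n$, while that of $\K$ is constant. Let $n^*$ be the largest $n$ with $|\A|\le|\K|$. Comparing densities shows that $n^*=(k+c^*+o(1))t$ as $k,t\to\infty$. Consider the following statement about $(n,k,s)$.
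\begin{itemize}
\item[$(\star)$] If $\F\subseteq\binom{[n]}k$ is stable, $\nu(\F)\le s$ and $|\F|\ge\max\{|\K|,|\A|\}$, then $\F=\K$ or $\F=\A$.
\end{itemize}

\begin{proposition}\label{prop:crit}
There is $K\ge3$ such that for all $k,s\ge K$ we have $n^*\ge kt$, and $(\star)$ holds for $n\in\{n^*,n^*+1\}$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples $\F$ to $(\star)$ with $k,t\to\infty$ and $n=(k+c^*+o(1))t$. No such $\F$ is contained in $\K$ or in $\A$. By Theorem~\ref{thm:stab}, we may assume that $\F\setminus\A$ or $\F\setminus\K$ has density $o(1)$. Put $\ell:=k-1$.

\smallskip
\emph{Case 1: $\F\setminus\A$ has density $o(1)$.} Let $m:=n-t$, and identify $(t,n]$ with $[m]$. Following \cite{Fr13}, define
\[
\G_i:=\{F\setminus[t]:F\in\F,\ F\cap[t]=\{t-i\}\}\quad(0\le i\le s),\qquad\F_\emptyset:=\{F\in\F:F\cap[t]=\emptyset\}.
\]
The families $\G_i$ are stable, nested and cross-dependent. By stability, every $\ell$-subset of a member of $\F_\emptyset$ lies in $\G_0$. In particular $\alpha>0$, as $\F\not\subseteq\A$. Since $|\F|\ge|\A|$,
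\begin{equation}\label{eq:cover}
\sum_{i=1}^s\beta_i\binom m\ell\le|\A\setminus\F|\le|\F\setminus\A|=|\F_\emptyset|+\alpha\binom m\ell.
\end{equation}
As $\binom nk=O(t)\binom m\ell$, this gives $\sum\beta_i=o(t)$, so Lemma~\ref{lem:nested} applies.

Suppose $\beta_1\le\eta/2$. Double counting gives $|\F_\emptyset|\le t\alpha\binom m\ell$, so $\beta_1\le(t+1)\alpha$ by \eqref{eq:cover}. This contradicts (i), because $\alpha>0$. If $\beta_1>\eta/2$, then
\[
\sum_{i=1}^s\beta_i\ge\max\{\eta/2,\tfrac34(j-1)\}=\Omega(j).
\]
But by (ii) and (iii), the right side of \eqref{eq:cover} is $o(j)\binom m\ell$, a contradiction.

\smallskip
\emph{Case 2: $\F\setminus\K$ has density $o(1)$.} Let $h:=\lceil t/2\rceil$ and $m:=kt-h$. For $x>m$, put
\[
\mathcal L_x:=\left\{G\in\binom{[m]}\ell:G\cup\{x\}\in\F\right\}.
\]
For $0\le i\le s$, let $w_i:=\max\{kt-i,m+1\}$ and $\G_i:=\mathcal L_{w_i}$. These families are stable and nested, and $\alpha>0$ as $\F\not\subseteq\K$. They are also cross-dependent. Indeed, let $G_i\in\G_i$ be disjoint. For $m<x\le kt$, exactly $kt-x$ of the $w_i$ exceed $x$. So the sets $G_i\cup\{w_i\}$ satisfy the condition of Lemma~\ref{lem:hall}, and $\nu(\F)\ge t$.

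The last vertex of a stable family has the least degree, so deleting it does not lower the density. Hence, for $x>m$, the number of members of $\F$ with largest element $x$ is at most $\binom{x-1}\ell$ times the density of $\mathcal L_x$. Since $|\F|\ge|\K|$,
\[
\sum_{i=1}^{h-1}\beta_i\binom{kt-i-1}\ell\le|\K\setminus\F|\le|\F\setminus\K|\le\alpha\left(\binom nk-\binom{kt-1}k\right).
\]
Uniformly in $i<h$ we have $\binom{kt-i-1}\ell=(e^{-i/t}+o(1))\binom{kt-1}\ell$. As $|\F\setminus\K|=o(t)\binom{kt-1}\ell$ and the $\beta_i$ are nonincreasing, $\sum_{i=1}^s\beta_i=o(t)$. So Lemma~\ref{lem:nested} applies. Also $e^{c^*}-1=1/(e-1)<0.59$, and hence eventually
\begin{equation}\label{eq:clique}
\sum_{i=1}^{h-1}e^{-i/t}\beta_i\le0.6\,t\alpha.
\end{equation}

If $\beta_1\le\eta/2$, this contradicts (i). Otherwise let $B:=\max\{\eta/2,\tfrac34(j-1)\}=\Omega(j)$. Since $j=o(t)$, the left side of \eqref{eq:clique} is at least $(1-o(1))B$. By (ii), the right side is at most $(0.8+o(1))B$, a contradiction.
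\end{proof}

It remains to deduce the other values of $n$, and to pass from stable families to arbitrary ones. Both steps are standard; for the last one see \cite{LM}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s_0$ be the maximum of $K$ and of the numbers $s(k)$ from Theorem~\ref{thm:CSW} with $3\le k\le K$. Fix $s\ge s_0$. We prove $(\star)$ for all $n\ge kt$ by induction on $k$, and for each $k$ by induction on $n$. Theorem~\ref{thm:CSW} covers $k\le K$, so let $k>K$ and let $\F$ be as in $(\star)$.

If $n\le n^*+1$, we apply Proposition~\ref{prop:crit}. For $n<n^*$ we regard $\F$ as a family on $[n^*]$. It avoids the vertex $n^*$, so it must be the clique.

Now let $n\ge n^*+2$. Put $\F_0:=\{F\in\F:n\notin F\}$ and $\F_1:=\{F\setminus\{n\}:n\in F\in\F\}$. Both are stable, and $\nu(\F_1)\le s$ by Lemma~\ref{lem:hall}. The cover is the larger construction for $(n-1,k)$ because $n-1>n^*$, and for $(n-1,k-1)$ by \eqref{eq:larger}. By induction,
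\[
|\F|=|\F_0|+|\F_1|\le\binom{n-1}k-\binom{n-1-s}k+\binom{n-1}{k-1}-\binom{n-1-s}{k-1}=|\A|.
\]
So equality holds, and $\F_0$ is the cover on $[n-1]$. Then $\{s+1,\dots,s+k\}\notin\F$, and stability gives $\F=\A$. This proves $(\star)$.

An arbitrary family can be made stable by a sequence of shifts, which preserve the size and do not increase $\nu$ (see \cite{Fr87}). This proves \eqref{eq:emc}. For the equality case, suppose that $\nu(\F)\le s$ and that a single shift, from a vertex $j$ to a vertex $i$, turns $\F$ into a copy $\F'\ne\F$ of $\K$ or $\A$. It suffices to show that $\F$ is such a copy too.

Let $S$ be the vertex set of the clique or the $s$-set of the cover that defines $\F'$. Then $i\in S$ and $j\notin S$. Put $X:=S\setminus\{i\}$ for the clique and $X:=[n]\setminus(S\cup\{j\})$ for the cover. For each $G\in\binom X{k-1}$, exactly one of $G\cup\{i\}$ and $G\cup\{j\}$ lies in $\F$, and $\F$ agrees with $\F'$ on all other sets. If $j$ is always chosen, then $\F$ is a copy of $\F'$.

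Otherwise both choices occur. The Kneser graph on $\binom X{k-1}$ is connected, so there are disjoint $G,G'$ with $G\cup\{i\},G'\cup\{j\}\in\F$. The other $n-2k$ vertices contain $s-1$ disjoint members of $\F'$, and these also belong to $\F$. This contradicts $\nu(\F)\le s$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFHRRS} N. Alon, P. Frankl, H. Huang, V. R\"odl, A. Ruci\'nski and B. Sudakov, Large matchings in uniform hypergraphs and the conjectures of Erd\H{o}s and Samuels, \emph{J. Combin. Theory Ser. A} 119 (2012), 1200--1215.
\bibitem{BH} F. Barthe and N. Huet, On Gaussian Brunn--Minkowski inequalities, arXiv:0804.0886.
\bibitem{Bor} C. Borell, Inequalities of the Brunn--Minkowski type for Gaussian measures, \emph{Probab. Theory Related Fields} 140 (2008), 195--205.
\bibitem{CLZ} M. Cao, H. Liu and H. Zhang, A near-optimal linear range for the Erd\H{o}s matching conjecture, arXiv:2608.19118.
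\bibitem{CSW} C. Chi, S. Sun and Y. Wang, A proof of the Erd\H{o}s matching conjecture for large matchings via sharp tail probability for sums of i.i.d.\ nonnegative random variables, arXiv:2610.16203.
\bibitem{Erd} P. Erd\H{o}s, A problem on independent $r$-tuples, \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 8 (1965), 93--95.
\bibitem{EG} P. Erd\H{o}s and T. Gallai, On maximal paths and circuits of graphs, \emph{Acta Math. Acad. Sci. Hungar.} 10 (1959), 337--356.
\bibitem{EKR} P. Erd\H{o}s, C. Ko and R. Rado, Intersection theorems for systems of finite sets, \emph{Quart. J. Math. Oxford Ser. (2)} 12 (1961), 313--320.
\bibitem{Fr87} P. Frankl, The shifting technique in extremal set theory, in \emph{Surveys in Combinatorics 1987}, London Math. Soc. Lecture Note Ser. 123, 81--110.
\bibitem{Fr13} P. Frankl, Improved bounds for Erd\H{o}s' matching conjecture, \emph{J. Combin. Theory Ser. A} 120 (2013), 1068--1072.
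\bibitem{Fr17} P. Frankl, On the maximum number of edges in a hypergraph with given matching number, \emph{Discrete Appl. Math.} 216 (2017), 562--581.
\bibitem{FK} P. Frankl and A. Kupavskii, The Erd\H{o}s matching conjecture and concentration inequalities, \emph{J. Combin. Theory Ser. B} 157 (2022), 366--400.
\bibitem{Fu} W. Fu, Y. Han, G. Wang, J. Yan, P. Zhang and Z. Zhou, Sharp small-deviation inequalities for sums of independent nonnegative random variables, arXiv:2607.23980.
\bibitem{Han} J. Han, Perfect matchings in hypergraphs and the Erd\H{o}s matching conjecture, \emph{SIAM J. Discrete Math.} 30 (2016), 1351--1357.
\bibitem{HLWY} J. Han, H. Lu, B. Wang and F. Yuan, Exact minimum $d$-degree thresholds for hypergraph perfect matchings, arXiv:2608.21347.
\bibitem{HN} Y. Han and Z. Nie, A sharp refinement of Samuels' inequality via cap moves, arXiv:2608.22816.
\bibitem{Kle} D. J. Kleitman, Maximal number of subsets of a finite set no $k$ of which are pairwise disjoint, \emph{J. Combin. Theory} 5 (1968), 157--163.
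\bibitem{KK} D. Kolupaev and A. Kupavskii, Erd\H{o}s matching conjecture for almost perfect matchings, \emph{Discrete Math.} 346 (2023).
\bibitem{KOT} D. K\"uhn, D. Osthus and T. Townsend, Fractional and integer matchings in uniform hypergraphs, \emph{European J. Combin.} 38 (2014), 83--96.
\bibitem{Ling} Z. Ling, On Samuels' conjecture, arXiv:2608.18392.
\bibitem{Lov} L. Lov\'asz, On the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} 25 (1979), 1--7.
\bibitem{LM} T. {\L}uczak and K. Mieczkowska, On Erd\H{o}s' extremal problem on matchings in hypergraphs, \emph{J. Combin. Theory Ser. A} 124 (2014), 178--194.
\bibitem{MvZ} D. M. Mason and W. R. van Zwet, A refinement of the KMT inequality for the uniform empirical process, \emph{Ann. Probab.} 15 (1987), 871--884.
\bibitem{MS} A. Milojevi\'c and B. Sudakov, Perfect matchings in hypergraphs and Feige's inequality, arXiv:2610.10380.
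\bibitem{Mis} T. K. Mishra, Erd\H{o}s matching (conjecture) theorem, arXiv:2602.01471.
\bibitem{NW} Z. Nie and J. Wei, On Feige's conjecture, arXiv:2607.24528.
\bibitem{Sato} K. Sato, \emph{L\'evy Processes and Infinitely Divisible Distributions}, Cambridge University Press, 1999.
\end{thebibliography}

\end{document}
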